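# Screening and prethermalization of strongly interacting dressed waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that dressed waves prethermalize at arbitrarily strong coupling in the Fermi–Pasta–Ulam–Tsingou (FPUT) chain with $n$-component displacements, for large $n$. In the Gibbs state and the thermodynamic limit, the energies of dressed wave packets are conserved for $n/\log^C n$ dressed periods, which is the kinetic time up to a logarithmic factor. Their correlations decay on this range at the rate of a linearized Zakharov equation with a screened vertex. The rate is explicit and crosses over from $g^2$ to $g^{1/p}$ as the coupling $g$ of the degree-$p$ anharmonicity grows. For fixed $n$, including the scalar chain, a fixed fraction of the correlation is lost within one dressed period.

*Introduction.*—A weakly anharmonic crystal loses the phases of its normal modes quickly and exchanges their energies slowly. For $H=H_0+gV$, kinetic theory places the slow stage at times of order $g^{-2}$ [1,2]. Wang, Zhang and Zhao [3], building on work on renormalized waves [4], proposed that this separation of time scales persists at large $g$ once the waves are dressed. A second-order closure, supported by simulations, gave them a thermalization time proportional to $g^{-2}$ at weak coupling and to $g^{-1/p}$ at strong coupling. The closure assumes that the interaction left after dressing is small.

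The rigorous results we know for FPUT chains require weak coupling. In the thermodynamic limit at low temperature, packet energies are conserved for times almost of the order of the inverse temperature [5]. This is the square root of the kinetic time. Vassilev and Wu [6] justified the kinetic rate for nonequilibrium data in the scalar quartic chain, up to the power $2/3$ of the kinetic time and with $g\to0$ as the chain grows. For fields with many components, screened kinetic equations at strong coupling have been obtained formally by summing bubble diagrams [7]. Their analogue for particles, the Lenard–Balescu equation, has been justified for short times or for simplified dynamics [8].

Is there a regime in which the proposal of Ref. [3] is a theorem, and what is the correct collision rate there? We show that the interaction left after dressing is not small in the scalar chain. With many components, its large part can be absorbed by dressing *pairs* of waves, and we control the rest almost up to the kinetic time, uniformly as $g\to\infty$. The main difficulty is that dressed pairs carry two collective modes, zero sound and a two-wave bound state.

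*Setup.*—Let $L$ be the Liouville operator, which is skew-adjoint in $L^2$ of the Gibbs measure. Suppose that a graded inner product space $\mathcal F=\bigoplus_m\mathcal F_m$ is mapped to polynomial observables by $J$, with
$$LJ=J(L_*+A).\tag{1}$$
Here the dressed generator $L_*$ is skew-adjoint and preserves $m$, while $A$ raises $m$ by at most $p$. Let $\Pi_I$ be the spectral projection of $-iL_*$ on an interval $I$. For a large parameter $n$, put $\ell=\log n$ and $R=(\delta-L_*)^{-1}$.

The following criterion reduces the long-time problem to a bound on resonant transitions. Resolvent expansions in a graded space are familiar from Ref. [9].

**Lemma 1.** Suppose that, on grades at most $2p\ell$, we have $\|L_*\|\le\ell^C$, that $\|J\|\le\ell^{Cm}$ on grades at most $m$, and that
$$\|\Pi_IA\Pi_I\|\le\ell^C\sqrt{|I|/n}\qquad\text{whenever }|I|\ge1/n.\tag{2}$$
Then there is $C'$ such that, for $\phi\in\mathcal F_1$ with $L_*\phi=0$ and $\ell^{C'}/n\le\delta\le1$,
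$$\|\delta(\delta-L)^{-1}J\phi-J\phi-JRA\phi\|\le\frac{\ell^{C'}}{n\delta}\|\phi\|.\tag{3}$$

*Proof.* Split the spectrum into $O(\ell)$ dyadic shells $|\delta-L_*|\asymp\Delta\ge\delta$. By (2), the block of $|R|^{1/2}A|R|^{1/2}$ between two shells has norm at most $\ell^C[n\min(\Delta_1,\Delta_2)]^{-1/2}$. Since $|R|^{-1/2}\phi=\delta^{1/2}\phi$, iteration gives
$$\|J(RA)^j\phi\|\le\zeta^j\|\phi\|,\qquad\zeta=\ell^{C}(n\delta)^{-1/2},$$
for $1\le j\le\ell+2$, after enlarging $C$. Choose $C'$ so that $\zeta\le1/\ell$, and put $k=\lceil\ell\rceil$. The sum $\Psi=\sum_{j=0}^k(RA)^j\phi$ satisfies
$$(\delta-L)J\Psi=\delta J\phi-JA(RA)^k\phi .$$
Since $\|(\delta-L)^{-1}\|\le n$, the last term produces an error at most $n\ell^C\zeta^{k+1}\|\phi\|\le\zeta^2\|\phi\|$. The terms with $j\ge2$ contribute $O(\zeta^2)\|\phi\|$. ∎

*Models and observables.*—On a ring of $N$ sites, let $r_j,v_j\in\mathbb R^n$ be the stretches and velocities. For even $p\ge4$, take
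$$H=\sum_j\left[\frac{|v_j|^2}2+\frac{|r_j|^2}2+\frac{gn}{p!}\Big(\frac{|r_j|^2}n\Big)^{p/2}\right],\tag{4}$$
with $\dot r_j=v_{j+1}-v_j$ and $\dot v_j=\partial_{r_j}H-\partial_{r_{j-1}}H$. The case $n=1$ is the chain of Ref. [3]. Averages $\langle\cdot\rangle$ refer to the product measure proportional to $e^{-H}$, the temperature having been absorbed into $g$.

Define the dressing factor $\eta>1$ and the residual coupling $\kappa$ by
$$\eta^2=1+\frac{g\,\eta^{2-p}}{(p-1)!},\qquad\kappa=\Big(\frac p2-1\Big)(1-\eta^{-2}).$$
Fix a nonconstant, even, $2\pi$-periodic function $\nu\in C^3$. With unitary Fourier transforms, the dressed packet energy is
$$\Phi=\tfrac12\sum_k\nu(k)\big(|\hat v_k|^2+\eta^2|\hat r_k|^2\big).$$
Let $C_\nu(t)$ be its normalized autocorrelation. In linear response, this is the fraction of an initial excess of $\Phi$ that remains at time $t$.

To write the collision rate, use the signed frequency $\omega_k=2\sin(k/2)$ with $k$ modulo $4\pi$, and put $f=\omega\nu$. Pairs of waves with total wave number $q\in[-\pi,\pi]$ form two channels, $k_1+k_2=q$ and $k_1+k_2=q+2\pi$. In channel $i$, the total frequency $x=\omega_{k_1}+\omega_{k_2}$ fills $[-a_i,a_i]$ with density $\mu_i$, where
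$$a_1=4|\sin(q/4)|,\qquad a_2=4\cos(q/4),\qquad\mu_i=\frac1{2\pi\sqrt{a_i^2-x^2}}.$$
Within a channel, $(q,x)$ determines the pair up to order. Let $w_i(q,x)$ be the value of $f(k_1)+f(k_2)$ on that pair, and define
$$\Gamma_\kappa=\frac12\int_{-\pi}^{\pi}\!dq\int_{-a_1}^{a_1}\!dx\,\frac{\mu_1\mu_2\,(w_1-w_2)^2}{(1+1/\kappa)^2+\pi^2x^2(\mu_1+\mu_2)^2}.\tag{5}$$
The numerator gives the linearized four-wave collision form [2]. The denominator is the screening. With bars denoting averages over $k$, the kinetic time is
$$\tau_K=\frac{n\,\Sigma}{\eta\,\Gamma_\kappa},\qquad\Sigma=\overline{\nu^2}-\frac{\kappa\,\bar\nu^2}{2(1+\kappa)}.$$

**Theorem.** Fix $p$, $\nu$ and $g_0>0$. There are $C$ and $N_0(n)$ such that the following holds as $n\to\infty$, uniformly in $g\ge g_0$ and $N\ge N_0(n)$. For $0\le\eta t\le n/\log^Cn$ we have $1-C_\nu(t)=O(\eta t/n)$. If in addition $\eta t\to\infty$, then
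$$C_\nu(t)=1-\big(1+o(1)\big)\frac t{\tau_K}.\tag{6}$$
Moreover $0<\Gamma_\kappa<\infty$, and there are positive constants $c_{\rm w},c_{\rm s}$ such that
$$\frac{\tau_K}n\sim\begin{cases}c_{\rm w}\,g^{-2},&g\to0,\\ c_{\rm s}\,g^{-1/p},&g\to\infty.\end{cases}\tag{7}$$

Define the thermalization time $\tau_{\rm th}$ as the first time at which $C_\nu$ reaches a fixed level below one. The theorem gives $\tau_{\rm th}\ge n/(\eta\log^Cn)$ for large $n$, however strong the coupling is. The next statement shows that large $n$ is needed.

**Proposition.** Fix $n\ge1$, $p$, $\nu$ and $g_0>0$. There is $c>0$ such that, for all $g\ge g_0$ and all large $N$,
$$c(\eta t)^2\le1-C_\nu(t)\le c^{-1}(\eta t)^2\qquad(0\le\eta t\le c).$$

In the scalar chain, therefore, the scale $g^{-1/p}$ is the dressed period itself, and the dressed energies are not adiabatic invariants.

*Analytical verification.*—Rescale $r\to r/\eta$ and $t\to t/\eta$. The potential becomes $V(r)=nU(s)$ with $s=|r|^2/n$, where
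$$\nabla V=\sigma(s)r,\qquad\sigma=2U'=\eta^{-2}+(1-\eta^{-2})s^{p/2-1}.$$
Thus $\sigma(1)=1$ and $\sigma'(1)=\kappa$. The range $g_0\le g\le\infty$ is now a compact family with $\kappa$ bounded below, which is why all constants are uniform in $g$.

Put $\lambda=\sqrt{2/n}$. In the Supplemental Material (SM) we construct a representation (1), graded by the number of pairs, that satisfies the hypotheses of Lemma 1. We also prove the following.

1. $A=\lambda(B_++B_-)+O(\ell^C/n)$, where $B_+$ splits one pair into two and $B_-$ merges two into one. On grades at most three, $J^*J=1+O(\lambda)$.
2. $\Phi-\langle\Phi\rangle=\lambda^{-1}J\phi_\nu$, where $\phi_\nu\in\mathcal F_1$, $L_*\phi_\nu=0$ and $\|\phi_\nu\|^2/N\to2\Sigma$.
3. $\lim_{N\to\infty}\delta\|RB_+\phi_\nu\|^2/N$ is bounded for $\delta\le1$. It tends to $\Gamma_\kappa$ as $\delta\to0$, uniformly in $g\ge g_0$.

*Proof of the theorem.* Facts 1 and 2 give $\operatorname{Var}\Phi=nN(\Sigma+o(1))$. Let $\rho(dx)$ be $x^2/N$ times the spectral measure of $\Phi$, which is even. Equation (3) and facts 1–3 give
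$$\int\frac{\delta\,\rho(dx)}{\delta^2+x^2}=\frac\delta N\|\delta(\delta-L)^{-1}\Phi-\Phi\|^2=\Gamma_\kappa+o(1)\tag{8}$$
for $\ell^C/n\ll\delta\ll1$. They give the bound $O(1)$ up to $\delta=1$. Taking $\delta=1/t$ yields $1-C_\nu=O(t/n)$ for $t\ge1$. For $t\le1$, use $\|L\Phi\|^2=O(N)$, which follows from (9) below.

Now let $t\to\infty$, and pass to a subsequence along which $\kappa$ converges. Put $\rho_t(\cdot)=t\rho(\cdot/t)$. By (8),
$$\int\frac{s\,\rho_t(dy)}{s^2+y^2}\to\Gamma_\kappa\qquad\text{for every }s>0 .$$
The continuity theorem for Stieltjes transforms shows that $\rho_t/(1+y^2)$ converges weakly to $\Gamma_\kappa\,dy/[\pi(1+y^2)]$. Hence
$$\frac{\langle(\Phi(t)-\Phi(0))^2\rangle}{Nt}=\int\frac{2(1-\cos y)}{y^2}\rho_t(dy)\to2\Gamma_\kappa .$$
This is (6), provided that $\Gamma_\kappa>0$.

If $\Gamma_\kappa=0$, then $w_1=w_2$ for $|x|\le a_1$. Apply this to the pair $(k,q-k)$ as $q\to0$. There $x=q\omega_k'+O(q^2)$ and $w_1=qf'(k)+O(q^2)$. Both waves of the matching pair in channel 2 have wave numbers $O(q)$ modulo $2\pi$, so $w_2=\nu(0)x+O(q^2)$. Thus $f'=\nu(0)\omega'$ and $\nu$ is constant, which we excluded.

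Finally, $\int\mu_1\mu_2\,dx\lesssim(a_2^2-a_1^2)^{-1/2}=(16\cos(q/2))^{-1/2}$, which is integrable in $q$. So $\Gamma_\kappa$ is finite, and $\Gamma_\kappa/\kappa^2$ has a finite positive limit as $\kappa\to0$. For small $g$, $\kappa$ is asymptotically proportional to $g$. For large $g$, $\kappa\to p/2-1$ and $\eta\sim[g/(p-1)!]^{1/p}$. This proves (7). ∎

*Proof of the proposition.* Regard $\nu$ as a Fourier multiplier. Then $L\Phi=\sum_j(\nabla V(r_j)-r_j)\cdot[(\nu v)_j-(\nu v)_{j+1}]$, and independence gives
$$\|L\Phi\|^2=n\big\langle(\sigma(s)-1)^2s\big\rangle\sum_k\nu(k)^2\omega_k^2.\tag{9}$$
The prefactor is bounded uniformly in $n$ by (S1). For fixed $n$ it is also bounded below.

The kernel of $\nu$ is summable, so $\Phi$ is a summable combination of the sums $\sum_j(r_j\cdot r_{j+l}+v_j\cdot v_{j+l})$. Each summand, and its image under $L^2$, is independent of all but boundedly many others. Hence $\operatorname{Var}\Phi\lesssim N$ and $\|L^2\Phi\|^2\lesssim N$, while the velocities alone give $\operatorname{Var}\Phi\gtrsim N$. Now use $\|\Phi(t)-\Phi-tL\Phi\|\le t^2\|L^2\Phi\|/2$. ∎

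*Conclusion and discussion.*—With many components, prethermalization of dressed waves holds at every coupling, and the kinetic time has the double scaling proposed in Ref. [3]. The collision term differs from the one proposed there in two ways. Four-wave resonances dominate for every $p$, and screening changes their rate by a factor of order one at strong coupling.

The theorem concerns equilibrium fluctuations and stops a power of $\log n$ short of $\tau_K$. It gives a lower bound on $\tau_{\rm th}$ and the exact decay rate before that time. It does not prove the final approach to equipartition.

## Supplemental Material

Constants depend only on $p$, $g_0$ and $\nu$, and $n$ is large. Averages over wave numbers are Riemann sums of functions whose Lipschitz constants are polynomial in $n$. We take $N_0(n)\ge n$ so large that replacing these sums by integrals affects no estimate.

### A. Representation by dressed pairs

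*One-site measure.* Write $\langle e^{\mathbf y\cdot r}\rangle=e^{nF(\xi)}$ with $\xi=\mathbf y\cdot\mathbf y/n$, and let $\langle\cdot\rangle_{\mathbf y}$ be the average tilted by $e^{\mathbf y\cdot r}$. Take $\mathbf y$ along the first axis. Put $r=(\sqrt n\,u,r_\perp)$ and $s_\perp=|r_\perp|^2/n$, so that $s=u^2+s_\perp$. The tilted weight is
$$s_\perp^{-3/2}\exp\{-n[U(s)-\tfrac12\log s_\perp-\sqrt\xi\,u]\}\,du\,ds_\perp .$$
For $\xi=0$, the phase has a unique nondegenerate minimum at $(0,1)$. The saddle-point method therefore applies uniformly for complex $\xi$ in a small fixed disc. The saddle satisfies $u=\sqrt\xi s_\perp$ and $s_\perp\sigma(s_\perp+\xi s_\perp^2)=1$.

It follows that $F$ and each $\langle s^a\rangle_{\mathbf y}$ are analytic and bounded on this disc, uniformly in $n$, and that $2F'=s_\perp+O(1/n)$. Up to errors $O(1/n)$,
$$\langle s^a\rangle=1,\qquad2F'(0)=1,\qquad2F''(0)=-\frac\kappa{1+\kappa}.\tag{S1}$$

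*Appell transform.* Let $Z=(r,v)$. The map $O\mapsto\tilde O(Z)=\langle O(Z+\cdot)\rangle$ is a bijection of polynomials. Its inverse $\mathcal A$ is Wick ordering with respect to the Gibbs measure, a tool used for kinetic problems in Ref. [10].

Put $\partial_j=\partial_{r_j}$ and $D_j=\partial_{v_j}-\partial_{v_{j+1}}$, so that $L=\sum_j[(v_{j+1}-v_j)\cdot\partial_j+\nabla V(r_j)\cdot D_j]$. Testing on exponentials shows that multiplication by $v_j$ transforms into $v_j+\partial_{v_j}$. Multiplication by $\nabla V(r_j)$ transforms into $\partial_j+W(r_j,\partial_j)$, with derivatives ordered to the right, where
$$W(\mathbf x,\mathbf y)=\langle\nabla V(r+\mathbf x)-\nabla V(r)\rangle_{\mathbf y}.$$
The two terms $\mp\partial_j\cdot D_j$ cancel, leaving
$$\tilde L=\sum_j[(v_{j+1}-v_j)\cdot\partial_j+W(r_j,\partial_j)\cdot D_j].$$

Let $(\xi_1,\xi_2,\xi_3)=(\mathbf x\cdot\mathbf x,\mathbf x\cdot\mathbf y,\mathbf y\cdot\mathbf y)/n$. Expand $\nabla V(r+\mathbf x)=\sigma(s+2\mathbf x\cdot r/n+\xi_1)(r+\mathbf x)$, and note that a factor $r$ acts on tilted averages as $\partial_{\mathbf y}+2F'\mathbf y$. This gives $W=W_1\mathbf x+W_2\mathbf y$. The $W_i$ are polynomials of degree less than $p$ in $\xi_1,\xi_2$, with uniformly bounded analytic coefficients in $\xi_3$. We have $W_2(0,0,\xi_3)=0$ and, up to $O(1/n)$,
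$$W_1(\xi_1,0,0)=\sigma(1+\xi_1),\qquad W_2(\xi_1,0,0)=\sigma(1+\xi_1)-1.\tag{S2}$$

*Pair space.* Let $\mathcal F_1$ consist of the complex symmetric $2N\times2N$ matrices, with Hilbert–Schmidt product $\langle\cdot,\cdot\rangle$. Put $\Xi(\phi)=(2n)^{-1/2}Z\cdot\phi Z$. The harmonic Liouville operator acts on $\phi$ as $ih_0$, with $h_0$ self-adjoint. Let $d_j$ be the matrix unit at $(r_j,r_j)$, and let $P$ project onto the span of the $d_j$. Define
$$M=1+\kappa P,\qquad h=Mh_0,\qquad(\phi,\phi')=\langle\phi,M^{-1}\phi'\rangle .$$
The operator $h$ is self-adjoint for $(\cdot,\cdot)$.

Let $\mathcal F_m$ be the $m$th symmetric tensor power, with squared norm $m!\langle\Psi,(M^{-1})^{\otimes m}\Psi\rangle$. Extend $\Xi$ multiplicatively, and set $J=\mathcal A\Xi$. Let $L_*$ act as $ih$ on each factor in turn.

Write $\mathsf a^*(\phi)$ for multiplication by $\phi$, and $\mathsf a(\phi)$ for the derivation that contracts one factor with $\langle\phi,\cdot\rangle$. Through $\Xi$, the operators at site $j$ lift to $\mathcal F$ as
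$$\xi_1=\lambda\mathsf a^*(d_j),\qquad\xi_3=\lambda\mathsf a(d_j)+O(n^{-3/2}),\qquad\partial_j\cdot D_j=\lambda^{-1}\mathsf a(-ih_0d_j)+O(n^{-1/2}).$$
The errors arise when the two derivatives hit different factors. They merge $\phi$ and $\phi'$ into the symmetric part of $\phi\psi\phi'$, with $\psi$ a bounded matrix supported at the site. The operators $r_j\cdot D_j$ and $n\xi_2$ lift to derivations that are bounded on $\mathcal F_1$. Each of these operators acts on at most two factors at a time, so its norm grows only polynomially with the grade.

On grades $O(\ell)$, a monomial $\xi_1^a\xi_2^b\xi_3^c$ thus has norm at most $\ell^{C(a+b+c)}n^{-(a+c)/2-b}$, and the series in $\xi_3$ is summable. The sum over sites costs only a factor $O(\ell)$. Indeed, each site term $X_j$ satisfies $X_j=\chi_jX_j\chi_j$, where $\chi_j$ projects orthogonally onto the tensor entries having an index in $\{r_j,v_j,v_{j+1}\}$. Since $\sum_j\chi_j\le4m$ on $\mathcal F_m$, the claim follows from Cauchy–Schwarz.

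By (S2), the terms of order one are the harmonic generator and $\kappa\xi_1\partial_j\cdot D_j$. Their sum is $L_*$. The terms of order $\lambda$ are

- $\xi_1r_j\cdot D_j$ and $\xi_1^2\partial_j\cdot D_j$, which split one pair;
- $(r_j\cdot D_j)\xi_3$, $\xi_2\partial_j\cdot D_j$ and $\xi_1\xi_3\partial_j\cdot D_j$, which merge two pairs.

This proves (1) and the expansion of $A$ in fact 1. If $\mathcal D_j$ is the lift of $r_j\cdot D_j$, then $B_+$ is the derivation extending
$$B_+\phi=\operatorname{Sym}\sum_jd_j\otimes\big[\kappa\mathcal D_j\phi+c\,\langle d_j,ih_0\phi\rangle d_j\big],\qquad c=O(1).\tag{S3}$$

*Bounds on $J$.* Give polynomials the Bargmann norm, in which monomials are orthogonal and $\|Z^\alpha\|^2=\alpha!$. Then $\|\Xi\Psi\|^2$ is a sum over $(2m)!$ permutations. Those that preserve the pairs give $m!\langle\Psi,\Psi\rangle$. Each other permutation has fewer loops of component indices and gains a factor $1/n$.

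The operator $\mathcal A^*\mathcal A$ is a product over sites and is the identity on velocities. Since $\mathcal Ae^{\mathbf y\cdot r}=e^{\mathbf y\cdot r-nF}$, its one-site normal-ordered symbol is
$$\exp n[F(\xi_1+2\xi_2+\xi_3)-F(\xi_1)-F(\xi_3)-\xi_2]=e^{F''(0)n\xi_1\xi_3}+O(\lambda),\tag{S4}$$
uniformly on the unit polydisc in $(\sqrt n\xi_1,n\xi_2,\sqrt n\xi_3)$. On degree at most $k$, these three operators have norm $O(k)$, and only powers up to $k$ contribute. Cauchy's estimates give the one-site bound $\|\mathcal A\|\le(Ck)^{Ck}$.

Monomials involving different sets of variables $r_j$ have orthogonal images under $\mathcal A$, because nonconstant Wick monomials have mean zero. For a given set there are at most $C^m$ assignments of degrees to its sites. Hence $\|J\|\le(Cm)^{Cm}$ on grades at most $m$, uniformly in $N$.

For $m\le3$, such a set has at most six elements. By (S1), the leading term of (S4) lifts, up to $O(1/n)$, to
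$${:}\exp\Big[-\frac\kappa{1+\kappa}\sum_j\mathsf a^*(d_j)\mathsf a(d_j)\Big]{:}\;=(M^{-1})^{\otimes m}.$$
Thus $J^*J=1+O(\lambda)$, which completes fact 1.

### B. Spectrum of one pair

Let $e_{r_j},e_{v_j}$ be the coordinate vectors. The vectors
$$e_k=(2N)^{-1/2}\sum_j\big(e^{-ikj}e_{r_j}+e^{-ik(j-1/2)}e_{v_j}\big),\qquad k\in\tfrac{2\pi}N\mathbb Z\ \text{ modulo }4\pi,$$
are orthonormal and have harmonic frequencies $\omega_k$. The space $\mathcal F_1$ splits into fibres $k_1+k_2\equiv q$ modulo $2\pi$. Identify a fibre with the symmetric functions of $(k_1,k_2)$ under the uniform probability measure, and write $\|\cdot\|_1$ for the $L^1$ norm.

In a fibre, $P$ projects onto the constant function $d=d_q=1$. On channel $i$ we have $h_0=\pm a_i\cos\theta$, with $\theta=(k_1-k_2)/4$. Note that $a_1\le2\sqrt2\le a_2\le4$.

On channel 2, $|\omega_{k_1}|+|\omega_{k_2}|\lesssim|q|+|h_0|$. Consequently every odd, $4\pi$-periodic Lipschitz function $\varphi$ satisfies
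$$|\varphi(k_1)+\varphi(k_2)|\lesssim|q|+|h_0|.\tag{S5}$$
On channel 1 this follows from oddness, and on channel 2 from $|\varphi|\lesssim|\omega|$.

Put $R_0=(z-h_0)^{-1}$, $G_i=\frac12(z^2-a_i^2)^{-1/2}$, $u_i=zG_i$ and $\alpha(\phi)=\kappa\langle d,h_0\phi\rangle$. Then $\langle d,R_0d\rangle=G_1+G_2$, and
$$h\phi=h_0\phi+\alpha(\phi)d,\qquad(z-h)^{-1}d=R_0d/\epsilon,\qquad\epsilon=1+\kappa-\kappa(u_1+u_2).$$
For $z=x+i\Delta$ with $|x|\le a_2$ and $0<\Delta\le\Delta_0$, define
$$\beta=a_1+|z|,\qquad\Theta=\big[\beta/\operatorname{dist}(z,\{\pm a_1,\pm a_2\})\big]^{1/2}\ge1 .$$
The *sound region* is
$$\mathcal S=\{(q,x):|x|\le c_1,\ (1+c_2)a_1\le|x|\le2a_1\}.$$
The small constants $c_2,c_1,\Delta_0$ are chosen in this order. Put $\vartheta=\beta$ on $\mathcal S$ and $\vartheta=1$ elsewhere. Let $S_q$ be the spectral measure of $d$ for $h$.

**Lemma 2.** We have $|\epsilon|\gtrsim\vartheta\Theta$. For $\Delta\ge1/n$, the following also hold.

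(a) $S_q([x-\Delta,x+\Delta])\lesssim\Delta/(\vartheta\beta)$.

(b) If $\|\phi\|=1$ and $\|(h-x)\phi\|\lesssim\Delta$, then
$$|\alpha(\phi)|^2\lesssim\frac\Delta\Theta,\qquad\|\phi\|_1^2\lesssim\frac{\ell^2\Delta\Theta}{\vartheta\beta},\qquad\|(|q|+|h_0|)\phi\|_1^2\lesssim\ell^2\Delta\Theta .$$

(c) Outside the band $[-a_2,a_2]$, the spectrum consists of two simple eigenvalues $\pm\Omega(q)$, with $\Omega-a_2\gtrsim1$. They satisfy
$$\max\Omega\le\sqrt2\min\Omega,\qquad|\Omega(q)-\Omega(q')|\le0.97\,a_1(q-q').$$

*Proof.* By symmetry take $x\ge0$. Factoring $z^2-a_i^2$ gives $|G_i|\lesssim\Theta/\beta$ and $\Theta\asymp1+|u_1|+|u_2|$. Both $u_i=\frac12(1-a_i^2/z^2)^{-1/2}$ lie in the closed fourth quadrant. Hence $|\epsilon|\gtrsim\Theta$ when $\Theta$ is large, and we may assume $\Theta=O(1)$.

If $\Delta\le x/2$, the argument of $z/\sqrt{a_2^2-z^2}$ lies in $[0,\arctan\frac12+\frac\pi4]$. Therefore $|\epsilon|\ge\kappa|\operatorname{Im}u_2|\gtrsim|z|$. This settles the case $|z|\ge c_1$.

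For $|z|\le c_1$, we have $\epsilon=1+\kappa-\kappa u_1+O(c_1)$. This is bounded away from zero unless $z/a_1$ is close to
$$\big[1-\kappa^2/(2+2\kappa)^2\big]^{-1/2}\in[1+2c_2,\,2/\sqrt3].$$
In that case $(q,x)\in\mathcal S$ and $\Delta\le x/2$, so $|\epsilon|\gtrsim|z|\asymp\beta$.

(a) The mass is at most $2\Delta|(d,(z-h)^{-1}d)|\lesssim\Delta\Theta/(\beta|\epsilon|)$.

(b) Put $\phi'=(z-h)\phi$. Then $\phi=R_0(\phi'+\alpha d)$ and $\alpha\epsilon=\kappa\langle d,h_0R_0\phi'\rangle$. Since $\langle d,h_0d\rangle=0$, we have
$$\operatorname{Im}(z\epsilon)=\Delta(1+\kappa\|h_0R_0d\|^2).$$
Cauchy–Schwarz now gives $|\alpha|^2\lesssim\Delta|z|/|\epsilon|\lesssim\Delta\beta/(\vartheta\Theta)$, which implies the first bound.

Next, $\|R_0d\|^2=|\operatorname{Im}(G_1+G_2)|/\Delta\lesssim\Theta/(\beta\Delta)$. Also $\|R_0d\|_1\lesssim\ell\Theta/\beta$. To see this, bound $|R_0|$ by a sum of Poisson kernels of $O(\ell)$ dyadic widths $y\ge\Delta$, and use that $|G_i(x+iy)|$ decreases in $y$. The second bound follows from $\|\phi\|_1\le\|R_0d\|\|\phi'\|+|\alpha|\|R_0d\|_1$. The third follows from $|q|+|h_0|\lesssim\beta+|z-h_0|$.

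(c) On $(a_2,\infty)$, the sum $u_1+u_2$ decreases from $\infty$ to $1$, so $\epsilon$ has exactly one zero $\Omega$. The inequality $u_2\le1+1/\kappa$ gives the gap.

Put $\gamma=\cos(q/2)$, so that $a_{1,2}^2=8(1\mp\gamma)$, and put $p_i=(1-a_i^2/\Omega^2)^{-3/2}$. Implicit differentiation gives
$$0\le\frac{d\log\Omega}{d\gamma}=\frac{4(p_2-p_1)}{a_1^2p_1+a_2^2p_2}\le\frac4{a_2^2}\min\Big(1,\frac{3a_2^2}{2\Omega^2}\Big).$$
Bounding the minimum by $1$ and integrating gives the ratio $\sqrt2$. Bounding it by $\sqrt{3/2}\,a_2/\Omega$ and using $|d\gamma/dq|=a_1a_2/16$ gives $|\Omega'|\le\sqrt3/2$. Finally $|q|\le\pi a_1(q)/(2\sqrt2)$, and $\pi\sqrt3/(4\sqrt2)<0.97$. ∎

### C. Resonant transitions

**Lemma 3.** On $\mathcal F_1$, we have $\|\Pi_IB_+\Pi_I\|^2\lesssim\ell^3\Delta$ whenever $\Delta=|I|\ge1/n$.

*Proof.* Since $B_+$ is bounded, we may assume $\Delta\le\Delta_0$. By translation invariance it suffices to take a unit vector $\phi\in\operatorname{Ran}\Pi_I$ in one fibre $Q$. We may assume that it lies in the band or is a bound state.

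Put $Q'=Q-q$ and
$$T_q=t_q\otimes1+1\otimes t_q,\qquad t_qe_k=\tfrac12\omega_k(e_{k-q}+e_{k-q+2\pi}).$$
Then $\sum_je^{iqj}\mathcal D_j=iT_q$ and $T_q^*d=h_0d$. Equation (S3) becomes
$$B_+\phi=\frac i{\sqrt N}\operatorname{Sym}\sum_qd_q\otimes M\big[\kappa T_q\phi+c'\alpha(\phi)d_{Q'}\big],\qquad c'=O(1).\tag{S6}$$
Before symmetrization, the squared norm of its projection by $\Pi_I$ is a constant times
$$\frac1N\sum_q\int S_q(d\varpi)\sup_\psi\big|\kappa\langle\psi,T_q\phi\rangle+c'\alpha(\phi)\langle\psi,d\rangle\big|^2.\tag{S7}$$
Here $\psi$ ranges over the unit vectors of $\operatorname{Ran}\Pi_{I-\varpi}$ in fibre $Q'$.

The terms with $|q|\lesssim\Delta$ contribute $O(\Delta)$, so assume $|q|\ge C\Delta$. We split the rest according to the spectral types of the two factors. Symmetrization is a contraction commuting with $\Pi_I$, and we need it only in the last case.

*Case 1: $\varpi$ is in the band, outside $\mathcal S$.* Resolve the second factor of (S6) spectrally and integrate over $\varpi$ first. By Lemma 2(a), the integral is $O(\Delta/|q|)$. Its average over $q$ is $O(\ell\Delta)$.

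*Case 2: $\varpi$ is a sound or bound frequency, and $\phi,\psi$ are in the band.* The $\alpha$ term in (S7) contributes $O(\Delta)$ by Lemma 2(b). For any operator $Y$, the identity $h=h_0+\alpha(\cdot)d$ gives
$$\big|\langle\psi,[(h_0+\varpi)Y-Yh_0]\phi\rangle\big|\lesssim\Delta\|Y\|+|\alpha(\phi)\langle\psi,Yd\rangle|+|\alpha(\psi)\langle Y^*d,\phi\rangle|.\tag{S8}$$
Suppose first that $\varpi=\pm\Omega(q)$. The operator $t_q$ changes a frequency by at most $a_2(q)$. By the gap, $T_q=(h_0+\varpi)Y-Yh_0$ has a solution with $\|Y\|\lesssim1$. Then (S8) is $O(\sqrt\Delta)$.

Suppose next that $(q,\varpi)\in\mathcal S$. Put $\mathsf D(k)=\varpi+\omega_{k-q}-\omega_k$, so that $|\mathsf D|\asymp|q|$. Take $Y=y\otimes1+1\otimes y$, where
$$ye_k=\frac{\omega_k}{2\mathsf D(k)}e_{k-q}-\frac14e_{k-q+2\pi}.$$
Direct substitution gives
$$T_q=(h_0+\varpi)Y-Yh_0+qX_q+\varpi X_q',$$
with $X_q,X_q'$ bounded and independent of $\varpi$. Since $|\varpi|\lesssim|q|$, the argument of Case 1 bounds the contribution of the last two terms by $Cq^2\cdot\Delta/q^2$.

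The function $\varphi(k)=q\omega_k/[2\mathsf D(k+q/2)]$ is odd and uniformly Lipschitz. Both $Yd$ and $Y^*d$ equal $q^{-1}[\varphi(k_1)+\varphi(k_2)]+O(1)$. Let $\Theta,\Theta'$ be the edge factors at the frequencies of $\phi,\psi$. By (S5) and Lemma 2(b), the square of (S8) is at most a constant times
$$\Delta+\frac{\ell^2\Delta^2}{q^2}\Big(\frac{\Theta'}\Theta+\frac\Theta{\Theta'}\Big).$$
The numerator and denominator of $\Theta^2$ are at least $\Delta$, and they change by $O(|q|)$ between $\phi$ and $\psi$. Both ratios are therefore $O(|q|/\Delta)$. The average over $q$ is $O(\ell^3\Delta)$.

*Case 3: $\varpi$ is a sound frequency, and $\phi$ or $\psi$ is bound.* For small $c_1$, the gap forces both to be bound, with the same sign. Lemma 2(c) then gives $a_1(q)\le|\varpi|\le0.97a_1(q)+O(\Delta)$. This contradicts $|q|\ge C\Delta$.

*Case 4: $\varpi$ is a bound frequency, and $\phi$ or $\psi$ is bound.* Three bound states cannot resonate, because $2\min\Omega-\max\Omega\gtrsim1$. So exactly one of $\phi,\psi$ is in the band. Up to $O(\Delta)$, its frequency is a difference of two values of $\Omega$, since a sum exceeds $4\sqrt2$. Thus $|x|\le0.97a_1+O(\Delta)$ in its fibre, and $\Theta=O(1)$.

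The normalized bound states $b_q^\pm=c_q/(\Omega(q)\mp h_0)$ are uniformly bounded functions. If $\psi$ is in the band, the integrand of (S7) is therefore at most
$$C\|\psi\|_1^2\lesssim\ell^2\Delta/(|Q'|+\Delta).$$
Its average over $q$ is $O(\ell^3\Delta)$.

If $\phi$ is in the band, we keep the symmetrization. The amplitude on $b_q^+\otimes b_{Q'}^-$ is a constant times $N^{-1/2}[\langle\Upsilon,\phi\rangle+O(\sqrt\Delta)]$, where
$$\Upsilon=(b_q^+,d)\,T_q^*b_{Q'}^-+(b_{Q'}^-,d)\,T_{Q'}^*b_q^+ .$$
The numbers $c_q$ and $(b_q^\pm,d)$ are even and Lipschitz in $q$, and they do not depend on the sign. Put $b(x)=c_q/(\Omega(q)-x)$. At $Q=0$ and $(k_1,k_2)=(k,-k)$,
$$T_{-q}^*b_q^+=\frac{\omega_k}2\sum_\pm\big[b(\pm\omega_{k+q}-\omega_k)-b(\omega_k\pm\omega_{k-q})\big]=-T_q^*b_{-q}^- .$$
Hence $\Upsilon=O(|Q|)$ on channel 1. On channel 2, $|\Upsilon|\lesssim|\omega_{k_1}|+|\omega_{k_2}|\lesssim|Q|+|h_0|$. Lemma 2(b) gives $|\langle\Upsilon,\phi\rangle|^2\lesssim\ell^2\Delta$. ∎

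*Proof of (2).* Take unit vectors $\phi\in\mathcal F_1$ and $\Psi\in\mathcal F_2$ in $\operatorname{Ran}\Pi_I$. Expand the identity $\langle J\Psi,LJ\phi\rangle+\langle LJ\Psi,J\phi\rangle=0$ using fact 1. On both vectors $L_*=ix+O(\Delta)$, with $x\in I$. The terms containing $ix$ cancel, and inner products between the images of different grades are $O(\lambda)$. After division by $\lambda$,
$$|(B_-\Psi,\phi)+(\Psi,B_+\phi)|\lesssim\Delta+\lambda .$$
So $B_-$, which is bounded, satisfies the estimate of Lemma 3 on $\mathcal F_2$.

On higher grades, diagonalize the pairs that take no part in the transition. They only translate $I$, and the combinatorial factors are polynomial in the grade. Finally, the remainder in $A$ has norm at most $\ell^C/n\le\ell^C\sqrt{\Delta/n}$. ∎

### D. The collision rate

Put $\phi_\nu=\sum_k\nu(k)e_k\otimes e_{-k}$, with $k$ taken modulo $4\pi$. Then $\Phi-\langle\Phi\rangle=\lambda^{-1}J\phi_\nu$ and $h_0\phi_\nu=0$. As $N\to\infty$, we have $\langle\phi_\nu,\phi_\nu\rangle/N\to2\overline{\nu^2}$ and $\langle\phi_\nu,P\phi_\nu\rangle/N\to\bar\nu^2$. This proves fact 2.

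Let $w=f(k_1)+f(k_2)$, which is orthogonal to $d$ in each fibre. We have $T_q\phi_\nu=-\sqrt N\,w$, so
$$B_+\phi_\nu=-i\kappa\operatorname{Sym}\sum_qd_q\otimes w_{-q}.$$
The reflection $k\to-k$ exchanges the fibres $\pm q$, fixes $d$, and reverses the signs of $h$ and $w$. Let $S_{dd},S_{dw},S_{ww}$ be the joint spectral measures of $d,w$ in fibre $q$. Then
$$\lim_{N\to\infty}\frac\delta N\|RB_+\phi_\nu\|^2=\kappa^2\!\int\!\frac{dq}{2\pi}\iint\frac{\delta\,[S_{dd}(dx)S_{ww}(dx')-S_{dw}(dx)S_{dw}(dx')]}{\delta^2+(x-x')^2}.\tag{S9}$$
If $x$ and $x'$ are the same bound frequency, the bracket vanishes. The other terms involving a bound state are $O(\delta)$ by the gap.

For $0<|q|<\pi$, the measures are absolutely continuous in the band. Indeed, their Stieltjes transforms have finite boundary values away from the four edges, and no edge is an eigenvalue because $R_0d\notin L^2$ there. We have
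$$(z-h)^{-1}w=R_0(w+\alpha_wd),\qquad\alpha_w=\kappa z\langle d,R_0w\rangle/\epsilon .$$
So the spectral density matrix at $x$ is the Gram matrix, with weights $\mu_1,\mu_2$, of the vectors $(1/\epsilon,1/\epsilon)$ and $(w_1+\alpha_w,w_2+\alpha_w)$ at $z=x+i0$. Its determinant is
$$\mu_1\mu_2(w_1-w_2)^2/|\epsilon|^2.\tag{S10}$$
This vanishes for $|x|>a_1$. For $|x|<a_1$, we have $|\epsilon|^2=(1+\kappa)^2+\pi^2\kappa^2x^2(\mu_1+\mu_2)^2$.

It remains to dominate the integrand in $q$. On channel $i$, the function $w$ is even and $2\pi$-periodic in $\theta$, and $|\partial_\theta^2w|\lesssim a_i$ because $f$ is odd and $C^3$. Hence $w_i$ is uniformly Lipschitz in $x$. Extend it by constants outside $[-a_i,a_i]$. Then $\epsilon\alpha_w=\kappa(u_1w_1+u_2w_2)+O(|x|)$, and
$$\epsilon(w_1+\alpha_w)=(1+\kappa)w_1+\kappa u_2(w_2-w_1)+O(|x|).$$
The same holds with the channels exchanged. By (S5), $|w_i|\lesssim\beta$. With $U_i=1+|u_i|$, the density of $S_{ww}$ is therefore at most
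$$C\beta^2(\mu_1U_2^2+\mu_2U_1^2)/|\epsilon|^2 .$$
On $\mathcal S$ this is $O(1)$, since $\mu_1=0$, $\mu_2U_1^2=O(1)$ and $|\epsilon|\gtrsim\beta$. Elsewhere $|\epsilon|\gtrsim U_1+U_2$ and $\beta\mu_i\lesssim U_i$, so it is at most
$$C\min(U_1,U_2)\lesssim(a_2^2-a_1^2)^{-1/2}.$$
This bound is integrable in $q$. Since $S_{dd}$ has mass at most one, it dominates the band part of the first term of (S9). The second term is bounded by the first, by Cauchy–Schwarz.

For fixed $0<|q|<\pi$, the densities are bounded and depend continuously on $\kappa$ in $L^2(dx)$. As $\delta\to0$, the double integral thus tends to $\pi$ times the integral of (S10), uniformly in $\kappa$. Dominated convergence gives (5), which proves fact 3. ∎
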